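\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
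\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\red}{\operatorname{red}}

\numberwithin{equation}{section}

\begin{document}

\title{Complex conjugation and the mod 2 cohomology of closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mod $2$ cohomology of a closed congruence hyperbolic manifold of dimension divisible by $4$ lies in the middle degree, after localizing at Hecke eigenvalues whose Galois representation has large image and takes complex conjugation to an involution of maximal rank. The localized $2$-adic cohomology is therefore torsion free, and the eigenvalues lift to characteristic zero. This is a vanishing theorem of Caraiani--Scholze type for spaces that are not hermitian. The proof realizes the manifold in the real locus of a descended unitary Shimura variety, and compares complex conjugation with Frobenius at an inert prime.
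\end{abstract}

\maketitle

\section{Introduction}

This paper uses complex conjugation on Shimura varieties to prove a vanishing theorem for the torsion cohomology of closed real hyperbolic manifolds. Consider a compact arithmetic locally symmetric manifold whose group has discrete series. Tempered automorphic representations contribute to its complex cohomology only in the middle degree. The same is expected with finite coefficients, after localizing at Hecke eigenvalues whose Galois representation is large enough. Statements of this kind are required by the Taylor--Wiles method (see \cite{CG}), and they are closely tied to the conjectures of Calegari and Emerton \cite{CE}. For Shimura varieties much is known, through the work of Caraiani and Scholze \cite{CS}, Boyer \cite{Boy}, Koshikawa \cite{Kos}, Yang and Zhu \cite{YZ}, and others. Those proofs rest on reduction modulo a prime or on $p$-adic geometry, and a hyperbolic manifold of dimension at least $3$ offers neither. We know of no earlier theorem of this type for closed hyperbolic manifolds of dimension at least $4$.

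Let $F\subset\R$ be a totally real field different from $\Q$. Let $H$ be the special orthogonal group of a quadratic form over $F$ of signature $(2m,1)$ at the given real place, and definite at the others. The locally symmetric spaces $Y_U$ of $H$ are closed hyperbolic manifolds of dimension $2m$. For $m\geq2$, their components account for all closed arithmetic hyperbolic $2m$-manifolds up to commensurability. Let $\n$ be a system of Hecke eigenvalues modulo $2$ associated with a representation $r:\Gal(\overline\Q/F)\to\GL_{2m}(\overline\F_2)$. Suppose that $m$ is even, that the image of $r$ is $\Sp_{2m}(\F_q)$ with $q\geq8$, and that $r(c)-1$ has rank $m$, where $c$ is complex conjugation. This rank is the largest that an involution allows in characteristic $2$. Our main result (Theorem \ref{thm:main}) is that
\[ H^i(Y_U,\overline\F_2)_{\n}=0\qquad\text{for all } i\neq m, \]
for every neat level $U$, with no condition at the primes above $2$. The theorem also covers smaller images (Definition \ref{dfn:odd}). It follows that the $2$-adic cohomology at $\n$ is torsion free in every weight, that $\n$ lifts to characteristic zero whenever it occurs, and that completed cohomology at $\n$ lives in a single degree (Corollary \ref{coro}). Our method does not reach odd primes or the other dimensions; see Remark \ref{rem:limits}.

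The link with algebraic geometry is the descent of Shimura varieties to totally real fields constructed by Blasius and Guerberoff \cite{BG}, following Taylor \cite{Tay} in the unitary case. In Section \ref{sec:real} we write this descent on integral models of a unitary Shimura variety $X$ of signature $(2m,1)$, and find $Y_U$ among its real points. We then apply Smith theory in the Hecke equivariant form due to Treumann and Venkatesh \cite{TV}. Smith theory forgets cohomological degrees, but with integral coefficients it remembers their parity. The problem becomes that of showing that $H^1(\langle c\rangle,M)=0$, where $M$ is the localized middle cohomology of $X$.

Since $X$ is defined over a real number field, $c$ belongs to a Galois group acting on $M$. In Section \ref{sec:odd} we construct another element of this group which agrees with $c$ on the relevant summand of $M$, and whose image under $r$ has no fixed vector. It can be approximated by Frobenius at a prime that is inert in the CM field. Section \ref{sec:reduction} studies the reductions of $X$. At split primes we adapt the arguments of Boyer and Koshikawa and the congruence relation of Wedhorn \cite{Wed2}. At inert primes we adapt the congruence relation of B\"ultel--Wedhorn \cite{BuW} and Koskivirta \cite{Ksk}. It shows that our summand factors through the permutation module on the components of the supersingular locus, much as in the work of Xiao and Zhu on Tate classes \cite{XZ}. A permutation module has no summand on which Frobenius acts by $-1$, and this gives the vanishing of $H^1$. In Section \ref{sec:vanishing} we assemble the pieces, and pass from parity to the middle degree by the familiar device of a regular weight. The new idea is the comparison of $c$ with an inert Frobenius. Both elements act only because $X$ has been descended.

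\subsection*{Notation and conventions}
Number fields are subfields of $\overline\Q\subset\C$, and $c$ is complex conjugation. We put $k=\overline\F_2$ and let $\cO$ be its ring of Witt vectors. \'Etale cohomology is geometric, and coefficients in $\cO$ or $k$ are obtained by extension of scalars from $\Z_2$ or $\F_2$. We write $\A_f$ for the finite ad\`eles of $F$. A prime of a number field has degree one if its residue field is a prime field. Such primes have density one, so they suffice for the Chebotarev theorem. Throughout, $m\geq1$ and $n=2m+1$.

\section{Hyperbolic manifolds, descent and real points}\label{sec:real}

We begin with the manifolds and their Hecke eigenvalues. We then introduce the Shimura variety, and reduce the vanishing of odd cohomology to a statement about complex conjugation.

\subsection{Hyperbolic manifolds}\label{subsec:hyp}
Let $F\neq\Q$ be totally real. Let $V_0$ be a quadratic space of dimension $n$ over $F$, of signature $(2m,1)$ at the inclusion $F\subset\R$ and positive definite at the other real places. Put $H=\SO(V_0)$, and let $\mathcal H^{2m}$ be the hyperbolic space of negative lines in $V_0\otimes_F\R$. For a neat compact open subgroup $U\subset H(\A_f)$, the quotient
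\[ Y_U=H(F)\backslash\mathcal H^{2m}\times H(\A_f)/U \]
is a closed hyperbolic manifold, possibly disconnected or non-orientable.

Fix a $U$-stable $\cO_F$-lattice $L_0\subset V_0$. Let $S$ be a finite set of rational primes containing $2$, outside which $F$ is unramified, $L_0$ is self-dual, and $U$ contains the full stabilizer of $L_0$. Let $\T_H$ be the spherical Hecke algebra of $H$ away from $S$, with coefficients in $\cO$.

For an unramified group over $F_v$, with maximal torus $T$ and unipotent radical $\mathsf N$ in a Borel subgroup, put $\Lambda=T(F_v)/T(\cO_{F_v})$. The constant term of a spherical function $f$ is
\[ \cS f=\sum_{\lambda\in\Lambda}\Bigl(\sum_{u\in\mathsf N(F_v)/\mathsf N(\cO_{F_v})}f(\lambda u)\Bigr)e^{\lambda}. \]
Its coefficients differ from those of the Satake transform by powers of the square root of the norm of $v$. If $v$ is odd, then $\cS$ is therefore the Satake isomorphism over $k$, onto the Weyl invariants of $k[\Lambda]$.

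An \emph{eigensystem} is a homomorphism of $\cO$-algebras $\chi_H:\T_H\to k$. We identify it with its kernel $\n$. At each place $v$ outside $S$ it is given by a character $\beta$ of $\Lambda_H=\Z^m$, with coordinates $\beta_1,\dots,\beta_m\in k^\times$. A continuous representation $r:\Gal(\overline\Q/F)\to\GL_{2m}(k)$ is \emph{associated} with $\n$ if, for every such $v$, it is unramified at $v$ and $r(\Frob_v)$ has eigenvalues $\beta_1^{\pm1},\dots,\beta_m^{\pm1}$. From now on we fix $\n$ and an associated $r$.

\subsection{The Shimura variety and its descent}\label{subsec:descent}
Choose a prime $D\equiv3\pmod4$ outside $S$. Put $K_0=\Q(\sqrt{-D})$ and $K=FK_0$. Let $j\in\R$ be the $j$-invariant of $\cO_{K_0}$, and put
\[ F'=F(j),\quad K'=K(j),\quad \Gamma=\Gal(\overline\Q/F'),\quad\Gamma_0=\Gal(\overline\Q/K'). \]
Then $\Gamma=\Gamma_0\sqcup c\Gamma_0$. The Hilbert class field $K_0(j)$ is Galois over $\Q$ and unramified at all primes other than $D$. The normal closure of the field cut out by $r$ is unramified at $D$. These fields are thus linearly disjoint over $\Q$, and
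\begin{equation}\label{eq:image} r(\Gamma_0)=r(\Gal(\overline\Q/F)). \end{equation}

Let $V=V_0\otimes_FK$ with the hermitian form extending that of $V_0$, and let $G=\operatorname{U}(V)$. Conjugation on $K$ induces involutions of $V$ and $G$, both denoted by $\theta$, and $G^\theta=\operatorname{O}(V_0)$. Let $N$ be a positive integer divisible by $D$ and by all primes in $S$. Let $\cU\subset G(\A_f)$ be the principal congruence subgroup of level $N$ for $L_0\otimes\cO_K$, and put $U(N)=\cU\cap H(\A_f)$. Until Theorem \ref{thm:main}, we write $Y=Y_{U(N)}$, replace $S$ by the set of primes dividing $N$, and restrict $\n$ accordingly.

Let $E$ be an elliptic curve over $F'$ with invariant $j$. Over $K'$ it has an action of $\cO_{K_0}$, normalized to induce the inclusion $K_0\subset\C$ on the Lie algebra. The abelian variety $A_0=E\otimes_\Z\cO_F$, polarized by means of the trace form, is defined over $F'$. Over $K'$ it has complex multiplication by $\cO_K$. Its type $\Phi$ consists of the embeddings extending $K_0\subset\C$. Let $\tau\in\Phi$ be the inclusion of $K$.

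We use the moduli problem of Rapoport, Smithling and Zhang \cite[\S\S3--4]{RSZ} (see also \cite[\S4]{LTXZZ}), with the auxiliary abelian variety $A_0$ held fixed. It classifies, up to quasi-isogeny, tuples $(A,\iota,\lambda,\eta)$, where:
\begin{itemize}
\item $A$ is an abelian scheme with an action $\iota$ of $K$, and $\Lie A$ has type $n\Phi-\tau+\bar\tau$;
\item $\lambda$ is a polarization whose Rosati involution induces conjugation on $K$;
\item $\eta$ is a $\cU$-orbit of isometries from $V\otimes_F\A_f$ to the hermitian module of $K$-linear maps from the adelic Tate module of $A_0$ to that of $A$.
\end{itemize}
It is represented by a smooth projective variety over $K'$ of dimension $2m$, with complex points
\[ G(F)\backslash\mathbb B\times G(\A_f)/\cU. \]
Here $\mathbb B$ is the ball of negative lines in $V\otimes_K\C$. For all but finitely many $p$, the same problem with prime-to-$p$ quasi-isogenies and polarizations gives a smooth projective model at the primes above $p$. We call these primes \emph{good}, requiring also that $p\nmid 6N$ and that $E$ have good reduction.

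Conjugation on $K'$ leaves the polarized variety $A_0$ unchanged and conjugates its $K$-action. Hence
\[ (A,\iota,\lambda,\eta)\longmapsto(A,\iota\circ c,\lambda,\eta\circ\theta) \]
is a descent datum from $K'$ to $F'$, on the variety and on its good models. We obtain a variety $X$ over $F'$, and smooth projective models $\cX$ at good primes. On $X(\C)$, complex conjugation is
\[ c[z,g]=[\theta z,\theta g]. \]
Indeed, conjugating both $A$ and $A_0$ changes neither $\Hom_K(H_1(A_0),H_1(A))$ nor the line on which the two complex structures disagree. This is the descent of \cite[\S2.3]{BG} for the involution $\theta$.

Let $\T_G$ be the spherical Hecke algebra of $G$ away from $S$, over $\cO$. Its action on $H^*(X,\cO)$ commutes with $\Gamma_0$, and $cfc=\theta(f)$ for $f\in\T_G$.

\subsection{Real points}\label{subsec:smith}
The natural map $Y\to X(\R)$ is injective. To see this, suppose that $\gamma\in G(F)$ and $u\in\cU$ identify two pairs in $\mathcal H^{2m}\times H(\A_f)$. Then $\gamma^{-1}\theta(\gamma)$ fixes a point of $\mathbb B$ and lies in a conjugate of $\cU$, so it is trivial by neatness. Thus $\gamma$ and $u$ are orthogonal. Moreover $\det\gamma=\det u^{-1}\equiv1\pmod N$, so both lie in $H$. Comparing dimensions, $Y$ is a union of connected components of $X(\R)$.

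For a $\theta$-invariant $f\in\T_G$, let $\Br(f)\in\T_H\otimes k$ be the reduction of its restriction to $H$. This is the Brauer homomorphism of \cite{TV}. We need it in coordinates. At $v$ outside $S$, a Witt basis of $L_0$ gives compatible Borel pairs of $H$ and $G$, with $\Lambda_H=\Lambda_G^\theta$. Define $\chi_G:\T_G\to k$ by evaluating $\cS f$ at the character
\[ \lambda\longmapsto\beta(\lambda+\theta\lambda)^{1/2} \]
of $\Lambda_G$, and let $\m=\ker\chi_G$. If $v$ splits in $K$, then $G(F_v)=\GL_n(F_v)$, and the Satake parameters of $\m$ are
\begin{equation}\label{eq:split} 1,\ \beta_1^{\pm1/2},\dots,\beta_m^{\pm1/2}. \end{equation}
If $v$ is inert, then $\Lambda_G=\Lambda_H$ and the character is $\beta$. The ideal $\m$ is stable under $\theta$ and under the inversion of double cosets. In particular $\Gamma$ acts on
\[ M=H^{2m}(X,\cO)_{\m}. \]

\begin{lemma}\label{lemma:brauer}
For $f\in\T_G$ we have $\chi_H(\Br(f\cdot\theta f))=\chi_G(f)^2$.
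\end{lemma}
\begin{proof}
The group $\mathsf N(\cO_{F_v})$ is pro-$p$ with $p$ odd, so every $\theta$-fixed coset in $\mathsf N(F_v)/\mathsf N(\cO_{F_v})$ has a $\theta$-fixed representative. The other cosets cancel in pairs modulo $2$. For invariant $f'$, it follows that $\cS(\Br f')$ is the part of $\cS f'$ supported on $\Lambda_H$.

Write $\cS f=\sum a_\lambda e^\lambda$, with $\lambda$ running over the direct sum of the local lattices. The coefficient of $\cS(f\cdot\theta f)$ at a $\theta$-fixed $\nu$ is $\sum_{\lambda+\theta\mu=\nu}a_\lambda a_\mu$. The terms with $\lambda\neq\mu$ cancel in pairs. Hence $\cS(\Br(f\cdot\theta f))=\sum a_\lambda^2e^{\lambda+\theta\lambda}$, and we evaluate at $\beta$.
\end{proof}

\begin{prop}\label{prop:smith}
Suppose that $H^i(X,\cO)_\m=0$ for $i\neq2m$, and that $H^1(\langle c\rangle,M)=0$. Then $H^i(Y,k)_\n=0$ for all odd $i$.
\end{prop}
\begin{proof}
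Choose $f\in\T_G$ with $\chi_G(f)=1$ which acts on $H^*(X,\cO)$ as the projector onto the $\m$-part. Then $t=f\cdot\theta f$ acts as the same projector. It is a linear combination of characteristic functions of $\theta$-stable finite unions $\mathcal D$ of double cosets. Each $\mathcal D$ gives a $c$-equivariant correspondence of finite coverings of $X(\C)$. So $t$ acts on the Borel equivariant cohomology, compatibly with the spectral sequence
\[ H^a(\langle c\rangle,H^b(X,\cO))\Longrightarrow H^{a+b}_{\langle c\rangle}(X(\C),\cO). \]
For finitely generated $\cO$-modules with an endomorphism $t$, taking the largest summand on which $t$ is invertible is exact. On $H^i_{\langle c\rangle}$ this summand is $H^{i-2m}(\langle c\rangle,M)$, which vanishes for odd $i$ by periodicity.

For large $i$, restriction to the fixed points gives
\[ H^i_{\langle c\rangle}(X(\C),\cO)\simeq H^i(X(\R)\times\R\mathbb P^\infty,\cO)\simeq\bigoplus_{b\equiv i\ (2)}H^b(X(\R),k). \]
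The second isomorphism holds because the cochain complex of $\R\mathbb P^\infty$ is quasi-isomorphic to $\cO\oplus k[-2]\oplus k[-4]\oplus\cdots$. An equivariant correspondence acts on the right hand side through its fixed locus, since a free action has no equivariant cohomology in large degree. Over a point of $Y$, the fibre of this fixed locus is $(\mathcal D/\cU)^\theta$. Outside $S$, a $\theta$-stable self-dual hermitian lattice comes from a self-dual quadratic lattice, and $H(F_v)$ permutes these transitively. So the fibre is $(\mathcal D\cap H(\A_f))/U(N)$. The same holds for the transposed correspondence. Therefore $H^b(Y,k)$ is a $t$-stable summand, on which $t$ acts as $\Br(t)$. By Lemma \ref{lemma:brauer}, $t$ is invertible on $H^b(Y,k)_\n$, which must then vanish for odd $b$.
\end{proof}

\section{Strongly odd representations}\label{sec:odd}

This section contains the group theory. We state the hypothesis on $r$, and use it to replace $c$ by an element with better eigenvalues.

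\subsection{The hypothesis}

\begin{dfn}\label{dfn:odd}
We say that $r$ is \emph{strongly odd} if its image contains
\begin{enumerate}[(i)]
\item an element with $2m$ distinct eigenvalues;
\item elements $\delta,g_1,\dots,g_s$ of odd order such that $r(c)$ inverts $\delta$, every $g_j$ commutes with $\delta$, the product $r(c)g_1\cdots g_s$ has no non-zero fixed vector, and for each $j$ the elements $g_j\delta^i$ ($i\in\Z$) have no common eigenvalue.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:sp}
Suppose that $m$ is even, that the image of $r$ is $\Sp_{2m}(\F_q)$ with $q\geq8$, and that $r(c)-1$ has rank $m$. Then $r$ is strongly odd.
\end{prop}
\begin{proof}
For (i), take a generator of a cyclic maximal torus of order $q^m+1$. For (ii), write $c$ for $r(c)$. The kernel and image of $c-1$ coincide and are Lagrangian. If $W$ is a Lagrangian complement to this subspace, then $\F_q^{2m}=W\oplus cW$. The symplectic transformations preserving both summands form a copy of $\GL(W)$. Let $\delta\in\GL(W)$ be a scalar $\zeta$ of order $q-1$. It acts on $cW$ by $\zeta^{-1}$, so $c$ inverts it.

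As $g$ runs over $\GL(W)$, the formula $B(w,w')=\langle cgw,w'\rangle$ gives every non-degenerate bilinear form on $W$. Since $m$ is even, we may choose $B$ to be a sum of blocks $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, so that $B+{}^tB$ is non-degenerate. The element $cg$ exchanges $W$ and $cW$. If it had a non-zero fixed vector, then $(cg)^2w=w$ for some non-zero $w\in W$. This would give
\[ B(w,w')=\langle(cg)^2w,cgw'\rangle=\langle w,cgw'\rangle=B(w',w) \]
for all $w'\in W$, a contradiction.

Finally, write $g=g_1\cdots g_s$ with each $g_j$ conjugate to some $\diag(a,1,\dots,1)$. Such elements have odd order and generate $\GL(W)$. The eigenvalues of $g_j\delta^i$ are $(a\zeta^i)^{\pm1}$ and $\zeta^{\pm i}$. A given number occurs among them for at most four classes of $i$ modulo $q-1\geq7$.
\end{proof}

\begin{ex}
Much smaller images are allowed. Let $m=2$ and $r=r_1\otimes r_2$, where $r_1$ has image $\SL_2(\F_q)$ with $q\geq4$, and $r_2$ has dihedral image of order $2e$, with $e\geq5$ odd and $r_2(c)\neq1$. The image of $r$ is the product of these groups. Take for $\delta$ a rotation of order $e$, and for the $g_j$ elements of odd order in $\SL_2(\F_q)$ such that $r_1(c)g_1\cdots g_s$ has order $3$. This gives (ii), and the product of $\delta$ with an element of order $3$ in $\SL_2(\F_q)$ gives (i).
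\end{ex}

\subsection{Replacing complex conjugation}

\begin{lemma}\label{lemma:replace}
Suppose that $r$ is strongly odd. Suppose also that, for all $\gamma\in\Gamma_0$, the square of any eigenvalue of $\gamma$ on $M/2M$ is either $1$ or an eigenvalue of $r(\gamma)$. Then there are a decomposition of $\T_G$-modules $M=M_0\oplus M_1$ and an element $g\in c\Gamma_0$ such that:
\begin{enumerate}[(a)]
\item both summands are stable under $c$ and $g$, and $g$ acts as $c$ on $M_0$;
\item $H^1(\langle c\rangle,M_1)=0$;
\item $1$ is not an eigenvalue of $r(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may replace $\Gamma$ by its image in $\Aut(M)\times\GL_{2m}(k)\times\Gamma/\Gamma_0$. The kernel $J$ of $r$ on $\Gamma_0$ then acts faithfully on $M$ and unipotently on $M/2M$, so it is a pro-$2$ group.

By (\ref{eq:image}) there is $\gamma\in\Gamma_0$ for which $r(\gamma)$ is the square root of $\delta$ in $\langle\delta\rangle$. The element $\gamma c\gamma^{-1}c\in\Gamma_0$ maps to $\delta$. It is a product of two involutions, one of which is $c$, so it is inverted by $c$. Let $\tilde\delta$ be its prime-to-$2$ part. It also maps to $\delta$, has the same order, and is inverted by $c$.

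Any lift of $g_j$ to $\Gamma_0$ normalizes $J\langle\tilde\delta\rangle$. By the Schur--Zassenhaus theorem we can correct it by an element of $J$ so that it normalizes $\langle\tilde\delta\rangle$. It then commutes with $\tilde\delta$, because $r$ is injective on $\langle\tilde\delta\rangle$. Taking the prime-to-$2$ part, we obtain a lift $\tilde g_j$ of odd order commuting with $\tilde\delta$. Put
\[ M_0=M^{\tilde\delta},\qquad M_1=(\tilde\delta-1)M,\qquad g=c\,\tilde g_1\cdots\tilde g_s. \]
Both $c$ and $g$ invert $\tilde\delta$, so they preserve the two summands. An eigenvalue of $\tilde g_j$ on $M_0/2M_0$ is an eigenvalue of every $\tilde g_j\tilde\delta^i$. By our assumption and Definition \ref{dfn:odd}, it equals $1$. Having odd order, $\tilde g_j$ is then trivial on $M_0$. This proves (a), and (c) holds by construction. Finally, $M_1$ is the sum of the eigenspaces of $\tilde\delta$ for roots of unity $\zeta\neq1$ of odd order, and $c$ exchanges those of $\zeta$ and $\zeta^{-1}$. So $M_1$ is an induced $\langle c\rangle$-module, which gives (b).
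\end{proof}

\subsection{Sign vectors}
Let $\phi$ be an automorphism of a module $P$ over $\cO$ or $\cO/4$. A \emph{sign pair} for $\phi$ consists of a vector $x\in P$ and a linear form $\ell$ on $P$ with
\[ \phi x=-x,\qquad\ell\circ\phi=-\ell,\qquad\ell(x)=1. \]

\begin{lemma}\label{lemma:sign}
\begin{enumerate}[(a)]
\item A finite free $\cO$-module $P$ with an involution $c$ such that $H^1(\langle c\rangle,P)\neq0$ has a sign pair.
\item If $\phi$ permutes a finite set $I$, then $(\cO/4)^I$ has no sign pair.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $P^-$ be the kernel of $1+c$. The quotient $P^-/(1-c)P$ is a non-zero $k$-vector space. So there is a surjection $\ell_0:P^-\to\cO$ taking $(1-c)P$ into $2\cO$. The form $\ell(y)=\frac12\ell_0(y-cy)$ extends $\ell_0$ and satisfies $\ell\circ c=-\ell$. Take $x\in P^-$ with $\ell_0(x)=1$.

(b) Suppose that $\phi x=-x$ and $\ell\circ\phi=-\ell$. The coordinates of $x$ and of $\ell$ alternate in sign along each orbit. On an orbit of odd length, those of $x$ are therefore divisible by $2$. An orbit of even length contributes an even number of equal terms to $\ell(x)$. Hence $\ell(x)$ is divisible by $2$.
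\end{proof}

\section{Reduction at split and inert primes}\label{sec:reduction}

The split primes will give the first hypothesis of Proposition \ref{prop:smith}, and the hypothesis of Lemma \ref{lemma:replace} on eigenvalues. The inert primes will give the permutation module.

\subsection{Split primes}

\begin{prop}\label{prop:split}
\begin{enumerate}[(a)]
\item For $\gamma\in\Gamma_0$, the square of any eigenvalue of $\gamma$ on $H^*(X,k)_\m$ is either $1$ or an eigenvalue of $r(\gamma)$.
\item If some element in the image of $r$ has $2m$ distinct eigenvalues, then $H^i(X,\cO)_\m=0$ for $i\neq2m$, the module $M$ is free over $\cO$, and $M/2M=H^{2m}(X,k)_\m$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\fP$ be a good prime of $K'$ of degree one, lying over the places $p$, $v$, $w$ of $\Q$, $F$, $K$. Let $\overline X$ be the geometric special fibre and $\Fr$ its Frobenius endomorphism. By the condition on the Lie algebra, $\cG=A[\bar w^\infty]$ has dimension $1$ and height $n$. The factor at $w$ is its dual, and the other factors of $A[p^\infty]$ are \'etale or multiplicative. For $x\in\overline X(\overline\F_p)$, a finite subgroup $C\subset\cG_x$ determines a point $x/C$: divide by $C$ at $\bar w$, and make the dual modification at $w$.

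The Frobenius of $E$ is an element $\pi\in\cO_{K_0}$ of norm $p$, which is a unit at $\bar w$. The relative Frobenius $A\to A^{(p)}$, composed with $\iota(\pi)^{-1}$, respects the polarizations and the level structures. It is an isomorphism away from $v$, and on $\cG$ its kernel is that of Frobenius. So $\Fr(x)=x/C$ for the connected subgroup $C$ of order $p$.

Let $T_j$ be the Hecke correspondence given by the subgroups of order $p^j$ in $\cG[p]$. Modulo $2$, its Satake transform is the $j$th elementary symmetric function of the parameters, or of their inverses. Modulo $\m$, the roots of $\sum_jT_jt^{n-j}$ are thus the elements (\ref{eq:split}).

A $p$-divisible group of dimension $1$ over $\overline\F_p$ has finitely many subgroups of each order. Hence the closure of $T_j$ in $\cX\times\cX$ is finite over both factors, and so is its normalization $\mathcal Z$ in the generic correspondence. By normality, the trace map on constant sheaves for the first projection $\mathcal Z\to\cX$ extends from the generic fibre. On the stalk at $x$, it weights each point of the fibre by the number of Hecke translates of a lift of $x$ that specialize to it. For $1\leq h\leq n$, let $X_h\subset\overline X$ be the locus where the connected part of $\cG$ has height $h$. These strata are stable under the correspondences. So the $T_j$ act on the groups $H^*_c(X_h,k)$, compatibly with the exact sequences relating them to $H^*(\overline X,k)=H^*(X,k)$.

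Over the perfection of $X_h$, which has the same cohomology, the connected-\'etale sequence splits. Let $T'_j$ be the correspondence given there by the \'etale subgroups of order $p^j$ in $\cG[p]$. The $T_j'$ commute with one another and with $\Fr$. The connected part of $\cG$ has a single subgroup of order $p^i$. Counting subspaces of $\F_p^n$, we find that the product of this subgroup with a given \'etale subgroup of order $p^{j-i}$ is the specialization of
\[ \binom hi_{\!p}\,p^{(h-i)(j-i)}\equiv\binom hi\pmod2 \]
subgroups of the $p$-torsion of a lift. The first factor is a Gaussian binomial coefficient. Thus $T_j=\sum_i\binom hi\Fr^iT'_{j-i}$ on $H_c^*(X_h,k)$, that is,
\begin{equation}\label{eq:factor}
\sum_{j=0}^nT_j\,t^{n-j}=(t-\Fr)^h\sum_{j=0}^{n-h}T'_j\,t^{n-h-j}.
\end{equation}

Consider the generalized eigenspace of $T_1,\dots,T_n$ in $H_c^*(X_h,k)$ prescribed by $\m$. By (\ref{eq:factor}), every eigenvalue of $\Fr$ on it occurs in (\ref{eq:split}) at least $h$ times. Together with the Chebotarev theorem, this proves (a).

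For (b), use (\ref{eq:image}) to choose $\fP$ so that the $\beta_i^{\pm1}$ are distinct. Then none of them is $1$, and (\ref{eq:split}) has no repetition. The generalized eigenspace therefore vanishes for $h\geq2$. The remaining stratum $X_1$ is the ordinary locus. It is smooth, and it is affine because it is the non-vanishing locus of the Hasse invariant, a section of an ample line bundle. So $H^i_c(X_1,k)=0$ for $i<2m$, and hence $H^i(X,k)_\m=0$ for $i<2m$. Poincar\'e duality gives the same for $i>2m$, since $\m$ is stable under inversion. The assertions over $\cO$ follow from the universal coefficient sequence.
\end{proof}

\subsection{Inert primes}
Now let $\fP$ be a good prime of $F'$ of degree one which is inert in $K'$, lying over $p$ and $v$. Then $F_v=\Q_p$ and $v$ is inert in $K$. Because of the descent, the special fibre is defined over $\F_p$. Let $\overline X$ and $\Fr$ be as before, so that $\Fr^2$ is the Frobenius of the moduli space over $\F_{p^2}$. Let $\phi\in c\Gamma_0$ be a geometric Frobenius element at $\fP$.

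We use three known facts. They concern only the $p$-divisible group $A[v^\infty]$, of signature $(2m,1)$, since the factors at the other places above $p$ are rigid.
\begin{enumerate}[(1)]
\item The $\mu$-ordinary locus is open and dense \cite{Wed1}. At its geometric points, $A[v^\infty]$ is the product of a multiplicative group of height $2$, the group $E[p^\infty]^{n-2}$, and an \'etale group of height $2$.
\item The supersingular locus $X^{ss}$ is closed of dimension $m$ (\cite{BuW}, \cite{VW}).
\item The Rapoport--Zink space of a point $x\notin X^{ss}$ has a reduced scheme of dimension zero (\cite{BuW}; see also \cite{GHN}). Thus only finitely many points are joined to $x$ by quasi-isogenies at $v$ of bounded denominator which respect all the structure.
\end{enumerate}

\begin{prop}\label{prop:inert}
There is a polynomial $R(t)\in\T_G[t]$, with $\theta$-invariant coefficients and with $\chi_G(R(t))=\det(t-r(\phi))$, which has the following property. Let $I$ be the set of irreducible components of $X^{ss}$ of dimension $m$. The endomorphism $R(\phi^2)$ of $H^{2m}(X,\cO)$ is, after a Tate twist, the composite of two $\phi$-equivariant maps
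\[ H^{2m}(X,\cO)(m)\longrightarrow\cO^I\longrightarrow H^{2m}(X,\cO)(m). \]
\end{prop}
\begin{proof}
Fix an isotropic line in $V_v$, and let $\mathsf M=K_v^\times\times\operatorname{U}_{n-2}(F_v)$ be the Levi quotient of its stabilizer. A self-dual lattice in $V_v$ has an associated graded lattice for the filtration by this line and its orthogonal. This defines a surjection from $G(F_v)/\cU_v$ to the set $\mathsf M/\mathsf M_0$ of graded self-dual lattices, and a homomorphism $\cS_{\mathsf M}$ from the spherical Hecke algebra of $G(F_v)$ to that of $\mathsf M$. The latter is a twist of the usual constant term. After rescaling $z_1$ by a power of $p$, the Satake isomorphism identifies it with the inclusion
\[ \cO[z_1^{\pm1},\dots,z_m^{\pm1}]^{W_G}\subset\cO[z_1^{\pm1},\dots,z_m^{\pm1}]^{W_{\mathsf M}}. \]
Only integral powers of $p$ occur here, since $\Lambda_G$ lies in the coroot lattice. Let $z$ be the central element of $\mathsf M$ acting on the three graded pieces by $p^{-1},1,p$. Its characteristic function corresponds to $p^az_1^{\pm1}$ for some $a\in\Z$. So it is a root of the image under $\cS_{\mathsf M}$ of
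\[ R(t)=\sum_jR_jt^j=\prod_{i=1}^m(t-p^az_i)(t-p^az_i^{-1}). \]
Since $p$ is odd, $\chi_G(R(t))$ has roots $\beta_i^{\pm1}$, as required. By the Cartan decomposition, every double coset at $v$ meets $H(F_v)$. It is therefore $\theta$-stable, and its correspondence is defined over $F'$.

Let $\overline R_j$ be the specialization of the cycle $R_j$ to $\overline X\times\overline X$ (see \cite[\S20.3]{Ful}), and put
\[ Z=\sum_j(1\times\Fr^{2j})_*\overline R_j. \]
This is a cycle of dimension $2m$ with coefficients in $\cO$. It is defined over $\F_p$, and it acts on cohomology as $R(\phi^2)$. We claim that it is supported on $X^{ss}\times X^{ss}$.

The two coordinates of a point in the support of $\overline R_j$ are joined by a quasi-isogeny of bounded denominator. In particular, if one is supersingular then so is the other. By (3), a component of $Z$ outside $X^{ss}\times X^{ss}$ is generically finite over a component of the first factor. It is thus detected by the fibre $Z(x)$ at a general closed point $x$. By (1), it suffices to show that $Z(x)=0$ for $\mu$-ordinary $x$.

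Lift $x$ to a point $\tilde x$ over the Witt vectors of $\overline\F_p$. The zero-cycle $\overline R_j(x)$ is the reduction of $R_j(\tilde x)$. Identify $V_v$ with the space of $K_v$-linear maps between the rational Tate modules of $A_0$ and $A_{\tilde x}$. The multiplicative and connected subgroups of $A_{\tilde x}[v^\infty]$ give an isotropic line and its orthogonal, and we may take this to be the line fixed above. A Hecke translate of $\tilde x$ corresponds to a self-dual lattice. The graded lattice determines the three graded pieces of its $p$-divisible group, with their quasi-isogenies to those of $A_{\tilde x}$. Over $\overline\F_p$, a $p$-divisible group is canonically the product of these pieces. So the reduction of the translate depends only on the graded lattice $\mu\in\mathsf M/\mathsf M_0$. Calling it $\red(\mu)$, we get
\[ \overline R_j(x)=\sum_\mu\cS_{\mathsf M}(R_j)(\mu)\,[\red(\mu)]. \]

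The curve $E$ is supersingular over $\F_p$ and $p\geq5$, so the square of its Frobenius is $-p$. Hence the relative Frobenius $A\to A^{(p^2)}$, divided by $-p$, respects the polarizations and level structures. It is an isomorphism on each factor of $A[p^\infty]$ that is a power of $E[p^\infty]$. By the condition on the Lie algebra, these include all the factors away from $v$. Up to isomorphism it is $p$ on the multiplicative part and $p^{-1}$ on the \'etale part. This says that $\Fr^2(\red(\mu))=\red(z\mu)$. So $Z(x)$ is the image under $\red$ of $\sum_j\cS_{\mathsf M}(R_j)z^j=0$, and the claim is proved.

By (2), we now have $Z=\sum_{C,C'\in I}s_{C,C'}\,[C\times C']$, where the coefficients $s_{C,C'}\in\cO$ are invariant under $\phi$. The two maps in the statement are
\[ y\longmapsto\Bigl(\sum_{C'}s_{C,C'}\int_{C'}y\Bigr)_{C\in I}\qquad\text{and}\qquad(a_C)_{C\in I}\longmapsto\sum_Ca_C[C].\qedhere \]
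\end{proof}

\section{Vanishing on closed hyperbolic manifolds}\label{sec:vanishing}

We can now compare complex conjugation with Frobenius. This gives vanishing in odd degrees at level $U(N)$, from which the main theorem will follow.

\begin{prop}\label{prop:parity}
If $m$ is even and $r$ is strongly odd, then $H^i(Y,k)_\n=0$ for all odd $i$.
\end{prop}
\begin{proof}
By Propositions \ref{prop:smith} and \ref{prop:split}(b), we need to show that $H^1(\langle c\rangle,M)=0$. Proposition \ref{prop:split} allows us to apply Lemma \ref{lemma:replace}, which gives $M_0$, $M_1$ and $g$. Suppose that $H^1(\langle c\rangle,M)\neq0$. Then $H^1(\langle c\rangle,M_0)\neq0$, and by Lemma \ref{lemma:sign}(a) there is a sign pair $(x,\ell)$ for $c$ on $M_0$. Extend $\ell$ by zero on $M_1$. Since $g$ acts as $c$ on $M_0$, we obtain a sign pair for $g$ on $M$.

By the Chebotarev theorem, there is a good prime of $F'$ of degree one with a geometric Frobenius element $\phi\in c\Gamma_0$ such that $r(\phi)=r(g)$, and such that $\phi$ acts as $g$ on $M/4M$. This prime is inert in $K'$. Let $R$ and $I$ be as in Proposition \ref{prop:inert}. Since $m$ is even, $p^m\equiv1\pmod4$, and the Tate twist can be ignored modulo $4$. So $R(\phi^2)$ is a composite of $\phi$-equivariant maps
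\[ M/4M\stackrel{\alpha}{\longrightarrow}(\cO/4)^I\stackrel{\alpha'}{\longrightarrow}M/4M. \]
On $M_0/4M_0$ we have $\phi^2=1$, so this composite acts there as $R(1)$. Now $\chi_G(R(1))=\det(1-r(g))\neq0$. Thus $R(1)$ is an automorphism of $M_0$, and it commutes with $c$ because it is $\theta$-invariant. It follows that
\[ \bigl(\alpha(R(1)^{-1}x),\ \ell\circ\alpha'\bigr) \]
is a sign pair for $\phi$ on $(\cO/4)^I$. This contradicts Lemma \ref{lemma:sign}(b).
\end{proof}

We return to an arbitrary neat level $U$ and to the set $S$ of Subsection \ref{subsec:hyp}. Let $U_2$ be the image of $U$ in $H(F\otimes\Q_2)$. A representation of $U_2$ defines a local system on $Y_U$, and $\T_H$ acts on its cohomology.

\begin{thm}\label{thm:main}
Suppose that the dimension $2m$ of the closed hyperbolic manifold $Y_U$ is divisible by $4$. Let $\n$ be an eigensystem associated with a strongly odd representation $r$. Then
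\[ H^i(Y_U,\mathcal A)_\n=0\qquad\text{for all }i\neq m \]
and every finite dimensional smooth $k$-representation $\mathcal A$ of $U_2$. In particular, this holds if the image of $r$ is $\Sp_{2m}(\F_q)$ with $q\geq8$ and $r(c)-1$ has rank $m$.
\end{thm}
\begin{proof}
Choose a non-zero algebraic representation $\xi$ of $\Res_{F/\Q}H$ over $\Q$, all of whose irreducible constituents over $\C$ have regular highest weight. The cohomology with coefficients in $\xi$ vanishes outside the middle degree $m$, at every level (see \cite{BW} and \cite{LS}). Choose a $U_2$-stable lattice in $\xi\otimes\Q_2$, and let $\mathcal L$ be its extension of scalars to $\cO$. Take $N$ as in Subsection \ref{subsec:descent}, so divisible that $U(N)$ lies in $U$ and acts trivially on $\mathcal L/2$ and on $\mathcal A$. It is normal in $U$, because $U$ stabilizes $L_0$. Omitting the Hecke operators at the primes dividing $N$ can only enlarge the localizations, so we may omit them.

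On $Y=Y_{U(N)}$, the Hecke module $H^i(Y,\mathcal L/2)$ is a direct sum of $\dim\xi$ copies of $H^i(Y,k)$. By Proposition \ref{prop:parity}, its localization vanishes for odd $i$. The exact sequences
\begin{equation}\label{eq:uc}
0\to H^i(Y,\mathcal L)_\n/2\to H^i(Y,\mathcal L/2)_\n\to H^{i+1}(Y,\mathcal L)_\n[2]\to0
\end{equation}
show that $H^i(Y,\mathcal L)_\n$ is zero for odd $i$ and torsion free for even $i$. By the choice of $\xi$, it is then zero for all $i\neq m$. Applying (\ref{eq:uc}) again, we get $H^i(Y,k)_\n=0$ for $i\neq m$.

The Hochschild--Serre spectral sequence of the covering $Y\to Y_U$ now gives $H^i(Y_U,\mathcal A)_\n=0$ for $i<m$, and likewise for the dual of $\mathcal A$. Poincar\'e duality needs no orientation in characteristic $2$, and every spherical double coset of $H$ is stable under inversion. Hence the groups also vanish for $i>m$. The last assertion follows from Proposition \ref{prop:sp}.
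\end{proof}

\begin{coro}\label{coro}
Under the hypotheses of Theorem \ref{thm:main}, the following hold.
\begin{enumerate}[(a)]
\item For every finite free $\cO$-module $\mathcal L$ with a continuous action of $U_2$, the module $H^*(Y_U,\mathcal L)_\n$ is free over $\cO$ and concentrated in degree $m$.
\item If $\n$ occurs in $H^*(Y_U,k)$, then it is the reduction of a system of eigenvalues occurring in $H^m(Y_U,\overline\Q_2)$.
\item The $2$-adic completed cohomology of the tower over $Y_U$, localized at $\n$, vanishes outside degree $m$.
\end{enumerate}
\end{coro}
\begin{proof}
Part (a) follows from the theorem for $\mathcal L/2$, and from (\ref{eq:uc}) on $Y_U$. For (b), the module $H^m(Y_U,\cO)_\n$ is free and non-zero, so it contains a Hecke eigenvector after an extension of scalars. For (c), apply the theorem at every level of the tower, pass to coefficients $\cO/2^s$ by d\'evissage, and take the limits.
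\end{proof}

\begin{rem}\label{rem:limits}
The expected vanishing is more general than what we have proved, in three ways. It should hold at every prime, whereas Smith theory for an involution sees only the prime $2$. It should hold for odd $m$, whereas the proof of Proposition \ref{prop:sp} needs a non-degenerate alternating form in dimension $m$. Finally, it should not depend on the rank of $r(c)-1$, which we use to make $c$ act freely on the part of $M$ that the supersingular cycles do not reach.
\end{rem}

\end{document}
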